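# A universal cutoff profile for random walks on symplectic forms and on $\mathrm{GL}_n(\mathbb F_q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. He proved that the random transvection walk on the symplectic forms on $\mathbb F_q^{2n}$ has cutoff at time $n$. We determine its limit profile, and we show that the same profile governs the walk generated by every non-central double coset. If the double coset has support $s$, the total variation distance at any time $t\ge3$ is an explicit function of $st-n$, up to an exponentially small error, uniformly in $q$. The proof also applies to all conjugacy class walks on $\mathrm{GL}_n(\mathbb F_q)$. It rests on bounds for spherical functions and characters with the sharp constant in the exponent.

## 1. Introduction

### 1.1 The walks

Let $q$ be a prime power. We treat a symplectic case (S) and a linear case (L) together. In both, $X=X_n$ is the set of invertible elements of a space $\mathcal A$ of matrices over $\mathbb F_q$.

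| | (S) | (L) |
|---|---|---|
| $\mathcal A$ | alternating $2n\times2n$ matrices | $n\times n$ matrices |
| group $G$ | $\mathrm{GL}_{2n}$, acting by $gxg^T$ | $\mathrm{GL}_n\times\mathrm{GL}_n$, acting by $gxh^{-1}$ |
| base point $o$ | the standard form $J$ | $I$ |
| $\operatorname{rk}$ | half the rank | the rank |
| $\Delta(x)$ | $\operatorname{Pf}x/\operatorname{Pf}J$ | $\det x$ |
| $Q$ | $q^2$ | $q$ |

The $G$-orbits on $X\times X$ are indexed by the conjugacy classes $\mu$ of $\mathrm{GL}_n(\mathbb F_q)$. Let $M_\mu$ represent $\mu$. A pair $(x,y)$ has *type* $\mu$ if $x^{-1}y$ is similar to $M_\mu\oplus M_\mu$ in case (S), or to $M_\mu$ in case (L). In case (S), type $\mu$ corresponds to the $\mathrm{Sp}_{2n}$-double coset of $M_\mu\oplus I_n$ [BKS]. For a pair of type $\mu$,
$$\Delta(y)=\Delta(x)\det M_\mu,\qquad \operatorname{rk}(y-x)=\operatorname{rank}(M_\mu-I).$$
The *support* $s$ of $\mu$ is the codimension of the largest eigenspace of $M_\mu$ over $\overline{\mathbb F}_q$.

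Fix a non-central $\mu$, so that $s\ge1$. The *$\mu$-walk* starts at $o$ and moves from $x$ to a uniformly chosen $y$ such that $(x,y)$ has type $\mu$. Let $W_t$ be its law at time $t$, let $U_t$ be uniform on the fibre $\{\Delta=(\det M_\mu)^t\}$, and put
$$\mathrm{TV}(t)=\|W_t-U_t\|_{\rm TV}.$$

He's walk is case (S) with $M_\mu$ a transvection, so $s=1$. His distance $\|P^{*t}*D-U\|$ equals $\mathrm{TV}(t)$, because his factor $D$ just places one translate of $P^{*t}$ on each coset of $\mathrm{SL}_{2n}$.

### 1.2 Previous results

In case (S), He [He1] proved for transvections that $\mathrm{TV}(n+c)\le Ae^{-Bc}$ and $\mathrm{TV}(n-c)\ge1-Ae^{-Bc}$. I know of no later improvement, and of no cutoff result for double cosets of support $s\ge2$.

In case (L), the transvection cutoff is due to Hildebrand [Hi]; see also [GH]. Bezrukavnikov, Liebeck, Shalev and Tiep [BLST, Theorem 1.10] proved $|\chi(g)|\le f(n-1)\chi(1)^{n_1/n}$ when the centralizer of $g$ lies in a split Levi subgroup with largest block $n_1$. Their $f$ grows factorially, and their mixing results take $q$ large in terms of $n$. For all elements and all $q$, Larsen and Tiep [LT1, Theorem 5.5] proved $|\chi(g)|\le\chi(1)^{1-\sigma s/n}$ for some absolute $\sigma>0$. This determines mixing times up to a constant factor.

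Sharp exponents have recently been obtained for symmetric groups [OTT] and compact classical groups [AGKL], and profiles for symmetric groups [Te2]. I know of no limit profile in case (S) or (L), even for transvections.

### 1.3 New results

Put $u=q/Q$ and, for $0\le k\le\infty$,
$$a_k=\prod_{i=1}^k(1-Q^{-i}),\qquad a'_k=\prod_{i=1}^k(1-q^{-1}Q^{1-i}).$$
For integers $k\ge0$ and $c$, define, with Gaussian binomial coefficients,
$$\pi(k)=\frac{u^{-k}Q^{-k^2}a'_\infty}{a_ka'_k},\qquad 
\rho_c(k)=\sum_{i=0}^k\binom ki_Q(uQ^{-c})^i\prod_{l>c+i}(1-Q^{-l}),$$
$$\Phi(c)=\sum_{k\ge0}\pi(k)\,\bigl(1-\rho_c(k)\bigr)_+ .$$
The product over $l$ vanishes when $c+i<0$.

**Theorem 1.** *There is an absolute constant $n_0$ such that, in both cases, for all $n\ge n_0$, all $q$, all non-central $\mu$ and all $t\ge3$,*
$$\bigl|\mathrm{TV}(t)-\Phi(st-n)\bigr|\le q^{-n/25}.$$
*If $Q\ge3$, which always holds in case (S), then*
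$$\Phi(c)=\begin{cases}a'_\infty\Bigl(1-\prod_{l>c}(1-Q^{-l})\Bigr),&c\ge0,\\[1mm] \pi(0)+\dots+\pi(|c|-1),&c<0.\end{cases}\tag{1}$$
*For every $Q$,*
$$\Phi(c)\le Q^{-c}\quad(c\ge0),\qquad 1-\Phi(c)=O(q^{-c^2})\quad(c<0).\tag{2}$$

For He's walk over $\mathbb F_2$, the distances at times $n-2,\ n-1,\ n,\ n+1$ therefore converge to approximately $0.979,\ 0.419,\ 0.131,\ 0.034$.

Since $\mathrm{TV}(t)$ is non-increasing, Theorem 1 gives, for $0<\varepsilon<1$ and $n\ge n_0(\varepsilon)$,
$$|t_{\rm mix}(\varepsilon)-n/s|\le 3+C_\varepsilon/s,$$
uniformly in $q$ and $\mu$. In particular, every sequence of these walks with $s=o(n)$ has cutoff at $n/s$ with a bounded window.

The hypothesis $t\ge3$ cannot be dropped. In case (L), take an involution of support $n/2$. Then $W_2$ is supported on $\{\operatorname{tr}x=\operatorname{tr}x^{-1}\}$. For fixed even $n\ge4$ and $q\to\infty$ we get $\mathrm{TV}(2)\to1$, whereas $\Phi(0)\to0$.

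The representation $L^2(X)$ of $G$ is multiplicity free. Let $\phi_\lambda$ be its spherical functions and $d_\lambda$ the dimensions of its constituents. In case (L), $\phi_\lambda=\chi_\lambda/\chi_\lambda(1)$ and $d_\lambda=\chi_\lambda(1)^2$.

**Theorem 2.** *In both cases, for all $n\ge n_0$, all $q$, all $\lambda$ and all non-central $\mu$:*

1. $|\phi_\lambda(\mu)|\le d_\lambda^{-(s-6\log_Qn)/(2n)}$;
2. *if $s\le2n/5$, then* $|\phi_\lambda(\mu)|\le d_\lambda^{-s/(2n)}$.

For $\mathrm{GL}_n(\mathbb F_q)$, part 2 reads $|\chi(g)|\le\chi(1)^{1-s/n}$. Together, the two parts replace the Larsen–Tiep constant $\sigma$ by $1-O(\log n/n)$ for all elements of $\mathrm{GL}_n(\mathbb F_q)$. No constant larger than $1$ is possible, by Proposition 4 and (9) below with $j=1$.

**Method and credit.** We compare the walk with a sum of independent random matrices in $\mathcal A$. Separating low and high representations to find a profile is Teyssier's method [Te1], extended to Gelfand pairs in [NO]. Comparison with a tractable measure was used for random transpositions in [JS]. The notion of level is from [GLT]. Precise estimates for low-degree characters, in the spirit of Proposition 4, appear in [LT2, §3].

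All implied constants are absolute, and $n$ is assumed to exceed an absolute constant. We often use
$$\tfrac14\le a_k,a'_k\le1,\qquad \frac{a_k}{a_\infty},\ \frac{a'_k}{a'_\infty}=1+O(Q^{-k}),\qquad Q^{-i(m-i)}\binom mi_Q=\frac{a_m}{a_ia_{m-i}}\in[1,4].$$
Also $|\mathcal A|=u^nQ^{n^2}$, $|X|=a'_n|\mathcal A|$, and $\pi(k)=O(q^{-k^2})$.

## 2. Spherical functions

### 2.1 Known facts

The facts in this subsection hold for every $n$. Notation for symmetric functions follows [Mac].

Let $\mathcal F$ be the set of Frobenius orbits on $\overline{\mathbb F}_q^\times$, and let $f_z$ be the orbit of $z$. Let $\mathcal T$ be the set of Frobenius orbits on the direct limit of the character groups of the $\mathbb F_{q^d}^\times$. The trivial character is $\mathbf 1\in\mathcal T$. The degree of an orbit is its size, and we write $q_\tau=q^{\deg\tau}$, $Q_f=Q^{\deg f}$, and so on.

Through the Jordan form, a type of size $n$ is a partition-valued function $\mu$ on $\mathcal F$ with $\sum_f\deg f\,|\mu(f)|=n$. We write $o$ also for the type of an identity matrix. A *label* $\lambda$ of size $n$ is defined in the same way on $\mathcal T$.

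Let $\alpha(\lambda)$ be the partition of $n$ listing the column lengths of all the $\lambda(\tau)$, each repeated $\deg\tau$ times. Define $\beta=\beta(\mu)$ likewise, so that $\beta_1=n-s$. The *level* of $\lambda$ is $j=n-\alpha(\lambda)_1$. Put
$$D(v)=\sum_{i<i'}v_iv_{i'},\qquad D_\lambda=D(\alpha(\lambda)).$$

Let $\mathcal R$ be the tensor product of copies of the ring of symmetric functions over $\mathbb C$, one for each $f\in\mathcal F$. It has the Hall–Littlewood basis
$$\prod_fQ_f^{-\mathsf n(\mu(f))}P_{\mu(f)}(f;Q_f^{-1}),\qquad \mathsf n(\nu)=\sum_i(i-1)\nu_i .$$
Write $F(\mu)$ for the coefficients of $F\in\mathcal R$ in this basis. This identifies the span of the basis elements of size $n$ with the functions on $X_n$ that depend only on the type of $(o,x)$.

For $\xi\in\tau$ and $d=\deg\tau$, symmetric functions "in $\tau$" are defined by
$$p_r(\tau)=(-1)^{rd-1}\sum_{z\in\mathbb F_{q^{rd}}^\times}\xi\bigl(N_{\mathbb F_{q^{rd}}/\mathbb F_{q^d}}z\bigr)\,p_{rd/\deg f_z}(f_z).\tag{3}$$

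**(F1)** The spherical functions of $X_n$ are indexed by the labels of size $n$, and
$$\phi_\lambda=P_\lambda/P_\lambda(o),\qquad P_\lambda=\prod_\tau P_{\lambda(\tau)}(\tau;q_\tau^{-1},Q_\tau^{-1}),$$
a product of Macdonald polynomials. The element $e_n(\mathbf 1)$ is the constant function $1$.

In case (L) this is Green's theorem [Mac, IV.6]. In case (S) it is [BKS, Theorem 6.6.1], in the symmetric function form given in [He2]. Inverting both parameters does not change a Macdonald polynomial [Mac, VI (4.14)].

**(F2)** With $\mathsf a$ and $\mathsf l$ the arm and leg of a box, put
$$H_\lambda=\prod_\tau\prod_{\square\in\lambda(\tau)}(1-q_\tau^{-\mathsf a}Q_\tau^{-\mathsf l-1}),\qquad H'_\lambda=\prod_\tau\prod_{\square\in\lambda(\tau)}(1-q_\tau^{-\mathsf a-1}Q_\tau^{-\mathsf l}).$$
Then
$$P_\lambda(o)=\frac{Q^{D_\lambda}a_n}{H_\lambda},\qquad d_\lambda=\frac{Q^{2D_\lambda}a_na'_n}{H_\lambda H'_\lambda}.\tag{4}$$
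Indeed, evaluation at $o$ is $\prod_{i\le n}(Q^i-1)$ times the specialization $p_r(\tau)\mapsto(Q_\tau^r-1)^{-1}$ [Mac, IV.6]. So the first formula is the principal specialization [Mac, VI (6.17)]. The second is the hook formula for $\chi_\lambda(1)^2$ in case (L), and for $\chi_{\lambda\cup\lambda}(1)$ in case (S) [BKS, Theorem 4.1.1].

**(F3)** The number of $y$ with $(x,y)$ of type $\mu$ is given by the formula for the size of the class $\mu$, with $q$ replaced by $Q$ [BKS, Proposition 2.3.6]. In particular, it is at least $\frac14Q^{2D(\beta)}\ge\frac14Q^{2s(n-s)}$.

**(F4)** Let $V_\mu$ be the direct sum over $f$ of the finite $\mathbb F_{Q_f}[[\varpi]]$-modules of types $\mu(f)$, viewed as a module over the product of these rings. By [Mac, III.3],
$$(F_1F_2)(\mu)=\sum_{V'\le V_\mu}F_1(\text{type of }V')\,F_2(\text{type of }V_\mu/V').$$
In a single tensor factor, $h_m$ takes the value $1$ on every partition of $m$, and Schur functions take non-negative values [Mac, III.4 Ex. 1 and III (6.5)].

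**(F5)** Over a discrete valuation ring with residue field of size $T$, a module of type $\nu$ has
$$\prod_kT^{\kappa'_{k+1}(\nu'_k-\kappa'_k)}\binom{\nu'_k-\kappa'_{k+1}}{\kappa'_k-\kappa'_{k+1}}_T\ \le\ \prod_k\binom{\nu'_k}{\kappa'_k}_T\tag{5}$$
submodules of type $\kappa$. The count is Birkhoff's formula; see [Bu]. The inequality follows by iterating $\binom mi_T\ge T^{m-i}\binom{m-1}{i-1}_T$.

**(F6)** For the uniform probability measure on $X$, the $\phi_\lambda$ are orthogonal, with $\|\phi_\lambda\|_2^2=1/d_\lambda$ and $|\phi_\lambda|\le1$. Moreover,
$$|X|\,W_t=\sum_\lambda d_\lambda\overline{\phi_\lambda(\mu)}^{\,t}\phi_\lambda\qquad(t\ge0).\tag{6}$$
These are standard facts about Gelfand pairs [Mac, VII.1].

### 2.2 Elementary consequences

**Scaling.** Replacing $M_\mu$ by $aM_\mu$, with $a\in\mathbb F_q^\times$, replaces the walk $x_t$ by $a^tx_t$. This preserves $\mathrm{TV}(t)$. It also preserves $|\phi_\lambda(\mu)|$, since scaling commutes with $G$ and so acts on each constituent by a scalar of modulus one.

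If $s<n/2$, the largest eigenspace is unique, so its eigenvalue lies in $\mathbb F_q$. **Whenever $s\le2n/5$, we assume that this eigenvalue is $1$.** Every step then has $\operatorname{rk}(y-x)=s$.

**Twisting.** Let $\theta$ be a character of $\mathbb F_q^\times$. Multiplication by $\theta\circ\Delta$ is the automorphism of $\mathcal R$ that scales $p_r(f)$ by $\theta(\prod_{z\in f}z)^r$. By (3), it sends $p_r(\tau)$ to $p_r(\theta\tau)$. Hence $\phi_{\theta\lambda}=(\theta\circ\Delta)\phi_\lambda$, where $\theta\lambda$ is the translated label.

Let
$$\mathcal L_j=\{\lambda:\ \ell(\lambda(\mathbf 1))=n-j\}.$$
For $j<n/2$, each label of level $j$ is uniquely of the form $\theta\lambda$ with $\lambda\in\mathcal L_j$. Deleting the first column of $\lambda(\mathbf 1)$ is then a bijection $\lambda\mapsto\bar\lambda$ from $\mathcal L_j$ to the labels of size $j$. The spherical functions of level $0$ are the $\theta\circ\Delta$.

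**Sizes.** Counting invariant factors shows that there are at most $(2q)^i\le q^{2i}$ types of size $i$, and there are equally many labels. Hence there are at most $q^{4j}$ labels of level $j\ge1$.

For a label of level $j$ we have $(n-j)^2\le\sum\alpha_i^2\le n(n-j)$. Such a label has at most $j+1$ columns, and each contributes a factor in $[\frac14,1]$ to $H_\lambda$ and to $H'_\lambda$. Therefore
$$\frac{nj}2\le D_\lambda\le nj,\qquad \frac14\le\frac{P_\lambda(o)}{Q^{D_\lambda}}\le4^{j+1},\qquad\frac1{16}\le\frac{d_\lambda}{Q^{2D_\lambda}}\le16^{j+1}.\tag{7}$$

Now let $\lambda\in\mathcal L_j$ with $j\le n/20$. Then $D_\lambda=D_{\bar\lambda}+j(n-j)$. The lowest $n-2j$ boxes of the deleted column have arm $0$, so $a_{n-j}\le H_\lambda/H_{\bar\lambda}\le a_{n-2j}$, and likewise with primes. Thus (4) gives
$$\frac{P_\lambda(o)}{P_{\bar\lambda}(o)}=\frac{Q^{j(n-j)}}{a_j}\bigl(1+O(Q^{-n/2})\bigr),\qquad\frac{d_\lambda}{d_{\bar\lambda}}=\frac{Q^{2j(n-j)}}{a_ja'_j}\bigl(1+O(Q^{-n/2})\bigr).\tag{8}$$
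Since the $d_{\bar\lambda}$ sum to $|X_j|$,
$$\sum_{\lambda\in\mathcal L_j}d_\lambda=\frac{u^jQ^{2jn-j^2}}{a_j}\bigl(1+O(Q^{-n/2})\bigr).\tag{9}$$

**Lemma 3.** *Consider Macdonald polynomials with both parameters in $(0,\frac12]$. Let $\nu$ be a partition with $\ell(\nu)\le h\le n$, and let $\nu^+$ be $\nu$ with a new first column of length $h$. Then*
$$e_hP_\nu=P_{\nu^+}+\sum_{r\ge1}\ \sum_{\ell(\kappa)=h+r}\psi_\kappa P_\kappa,\qquad\psi_\kappa\ge0,\qquad\sum_{\ell(\kappa)=h+r}\psi_\kappa\le(16n)^r.$$
*Each $\kappa$ of length $h+r$ that occurs satisfies $D(\kappa')\le D((\nu^+)')-r(h-\ell(\nu))$.*

*Proof.* Call the parameters $\mathsf q,\mathsf t$. By the Pieri rule [Mac, VI (6.24)], $\kappa/\nu$ runs over the vertical strips of size $h$. The coefficient is the product of $b_\kappa(\square)/b_\nu(\square)$ over the boxes whose column meets the strip and whose row does not, where
$$b(\square)=\frac{1-\mathsf q^{\mathsf a}\mathsf t^{\mathsf l+1}}{1-\mathsf q^{\mathsf a+1}\mathsf t^{\mathsf l}}.$$

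If $\ell(\kappa)=h+r$, exactly $r$ rows miss the strip. They are rows of $\nu$ and they determine $\kappa$, so there are at most $n^r$ choices. Each such row contributes at most $\prod_{\mathsf a\ge0}(1-2^{-\mathsf a-1})^{-2}<16$. For $r=0$ we get $\nu^+$ with coefficient $1$.

Finally, $\kappa'_1=h+r$ and $\kappa'_{i+1}=\nu'_i-r_i$, where $r_i\ge0$ and $\sum r_i=r$. So the sum of the squared column lengths of $\kappa$ exceeds that of $\nu^+$ by at least $2r(h-\nu'_1)$. ∎

## 3. Low levels

**Proposition 4.** *If $s\le2n/5$, $j\le n/20$ and $\lambda\in\mathcal L_j$, then*
$$\phi_\lambda(\mu)=Q^{-js}\bigl(1+O(Q^{-n/10})\bigr).$$

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Put $\nu=\bar\lambda$. By (F4),
$$\bigl(e_{n-j}(\mathbf 1)P_\nu\bigr)(\mu)=P_\nu(o)\sum_{V'}\phi_\nu(\text{type of }V'),$$
where $V'$ runs over the submodules of $V_\mu$ whose type has size $j$.

Exactly $\binom{n-s}j_Q$ of these have type $o$, and each contributes $1$. For any other $V'$, the partition at $f_1$ has length $j-r$ for some $r\ge1$. By (5) and the inequality $\binom mi_{Q^e}\le\binom mi_Q^e$, the number of $V'$ with a given $r$ is at most
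$$\binom{n-s}{j-r}_Q\sum_{\gamma_2+\gamma_3+\dots=r}\ \prod_{k\ge2}\binom{\beta_k}{\gamma_k}_Q\le\binom{n-s}{j-r}_Q\binom sr_Q\le16\,Q^{-r(n-2s-2j)}\binom{n-s}j_Q .$$
The first inequality holds because the sum counts those $r$-dimensional subspaces of $\mathbb F_Q^s$ that respect a fixed direct sum decomposition.

Since $n-2s-2j\ge n/10$ and $|\phi_\nu|\le1$, (8) gives
$$\frac{(e_{n-j}(\mathbf 1)P_\nu)(\mu)}{P_\lambda(o)}=Q^{-js}\bigl(1+O(Q^{-n/10})\bigr).$$
By Lemma 3, the left side equals
$$\phi_\lambda(\mu)+\sum_{r\ge1}\sum_{\kappa\in\mathcal L_{j-r}}\psi_\kappa\frac{P_\kappa(o)}{P_\lambda(o)}\phi_\kappa(\mu).$$
For the terms that occur, Lemma 3 and (7) give $P_\kappa(o)/P_\lambda(o)\le4^{j+2}Q^{-r(n-2j)}$. By induction, $|\phi_\kappa(\mu)|\le2Q^{-(j-r)s}$. As $n-2j-s\ge n/2$ and $4^j\le Q^{n/10}$, the double sum has modulus at most
$$2\cdot4^{j+2}Q^{-js}\sum_{r\ge1}(16nQ^{-n/2})^r=O(nQ^{-2n/5})\,Q^{-js}.$$
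The induction hypothesis was used only with the constant $2$, so the implied constant does not grow with $j$. ∎

## 4. A bound for all levels

**Proposition 5.** *For every $\lambda$ of level $j$ and every $\mu$,*
$$|\phi_\lambda(\mu)|\le16\,(32n)^{2j}\,d_\lambda^{-s/(2n)}.$$
*If $s\le2n/5$, the right side may be multiplied by $Q^{-sj^2/(40n)}$.*

*Proof.* **Step 1: expansion in elementary symmetric functions.** Let $\nu$ be a partition with $|\nu|\le n$, and put $i=|\nu|-\ell(\nu)$. By triangularity, $P_\nu$ is a linear combination of the $e_{\sigma'}$ with $\sigma\le\nu$ in dominance order. We claim that the absolute values of the coefficients sum to at most $(64n)^i$.

If $i=0$, then $P_\nu=e_{|\nu|}$. Otherwise, apply Lemma 3 to $\nu$ with its first column deleted. By induction on $i$, the sum is at most
$$(64n)^{i-1}+\sum_{r\ge1}(16n)^r(64n)^{i-r}\le(64n)^i,$$
which proves the claim.

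We have $\sum_\tau(|\lambda(\tau)|-\ell(\lambda(\tau)))\le j$. Hence
$$P_\lambda=\sum_\sigma c_\sigma E_\sigma,\qquad E_\sigma=\prod_\tau e_{\sigma(\tau)'}(\tau),\qquad\sum_\sigma|c_\sigma|\le(64n)^j.\tag{10}$$
Each label $\sigma$ here satisfies $\sigma(\tau)'\ge\lambda(\tau)'$ for all $\tau$. So its level is at most $j$, and $D_\sigma\le D_\lambda$.

**Step 2: reduction to contingency tables.** For non-negative integer vectors $v,w$, let
$$\mathcal N_T(v,w)=\sum_\gamma\prod_k\binom{w_k}{\gamma_{1k},\gamma_{2k},\dots}_T,$$
where $\gamma$ runs over the non-negative integer matrices with row sums $v$ and column sums $w$. This is a polynomial in $T$ with non-negative integer coefficients, so $\mathcal N_{Q^e}\le(\mathcal N_Q)^e$. We claim that
$$|E_\sigma(\mu)|\le\mathcal N_Q(\alpha(\sigma),\beta).\tag{11}$$

First work in the tensor factor $f$. By (F4), the value of $\prod_ih_{v_i}$ at a partition $\nu$ counts the flags of submodules with successive quotients of lengths $v_i$. Applying (5) at each step of the flag gives
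$$\Bigl(\prod_ih_{v_i}\Bigr)(\nu)\le\mathcal N_{Q_f}(v,\nu').\tag{12}$$

Write $F\preceq F'$ if each Schur coefficient of $F$ is bounded in modulus by the corresponding coefficient of $F'$. This relation is preserved by products, and by (F4) it implies $|F(\nu)|\le F'(\nu)$. We have $p_b\preceq h_1^b$, and plethysms of Schur functions are Schur positive [Mac, I.8]. Hence
$$p_b\circ h_m\preceq h_m^b.\tag{13}$$

Now fix $\xi\in\tau$ with $\deg\tau=d$. Let $\mathcal O$ run over the orbits of $z\mapsto z^{q^d}$ on $\overline{\mathbb F}_q^\times$. An orbit $f\in\mathcal F$ of degree $e$ splits into $\gcd(d,e)$ such orbits. For each of them put
$$f_{\mathcal O}=f,\qquad b_{\mathcal O}=d/\gcd(d,e),\qquad\zeta_{\mathcal O}=\xi\Bigl(\prod_{z\in\mathcal O}z\Bigr).$$
The orbit $\mathcal O$ occurs in the sum (3) exactly when $r=k|\mathcal O|$ for an integer $k$. It then contributes $|\mathcal O|\,\zeta_{\mathcal O}^k\,p_{kb_{\mathcal O}}(f_{\mathcal O})$. Therefore
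$$\sum_me_m(\tau)\bigl((-1)^{d-1}y\bigr)^m=\prod_{\mathcal O}\exp\sum_{k\ge1}\frac{(\zeta_{\mathcal O}y^{|\mathcal O|})^k}{k}p_{kb_{\mathcal O}}(f_{\mathcal O})=\prod_{\mathcal O}\sum_{m\ge0}(\zeta_{\mathcal O}y^{|\mathcal O|})^m(p_{b_{\mathcal O}}\circ h_m)(f_{\mathcal O}).$$

Write $E_\sigma=\prod_ie_{m_i}(\tau_i)$ and $d_i=\deg\tau_i$, and expand each factor in this way. The terms have coefficients of modulus one. They are indexed by the families $(m_{i,\mathcal O})$ with $\sum_{\mathcal O}|\mathcal O|\,m_{i,\mathcal O}=m_i$ for each $i$.

Given such a family and $z\in\overline{\mathbb F}_q^\times$, define a vector $v_z$ indexed by the pairs $(i,a)$ with $0\le a<d_i$. Its entry at $(i,a)$ is $m_{i,\mathcal O}$, where $\mathcal O$ is the orbit containing $z^{q^a}$. These vectors have three properties:

- The $v_z$ determine the family.
- Their sum over $z$ is $\alpha(\sigma)$, suitably indexed.
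- For each $i$ and each $\mathcal O\subset f_z$, exactly $b_{\mathcal O}$ values of $a$ select $\mathcal O$.

By the third property, (13) and (12), the $f$-factor of the corresponding term, evaluated at $\mu(f)$, has modulus at most
$$\mathcal N_{Q_f}(v_{z_0},\mu(f)')\le\prod_{z\in f}\mathcal N_Q(v_z,\mu(f)')\qquad(z_0\in f).$$
Here we used that the $v_z$ with $z\in f$ are permutations of one another. Multiply over $f$, and enlarge the sum to all families $(v_z)$ with sum $\alpha(\sigma)$. The result is $\mathcal N_Q(\alpha(\sigma),\beta)$, which proves (11).

**Step 3: counting tables.** A table $\gamma$ in (11) has total at most $j$ outside its largest row, and that row is determined by the others. So there are at most $n^j$ tables.

A Gaussian multinomial with parts $v$ equals $Q^{D(v)}a_{\sum v_i}/\prod_i a_{v_i}$, which is at most $Q^{D(v)}4^{\#\{i\ge2:\,v_i>0\}}$. Consequently
$$|E_\sigma(\mu)|\le(4n)^j\max_\gamma Q^{\mathcal E(\gamma)},\qquad\mathcal E(\gamma)=\sum_kD(\gamma_{\bullet k}).\tag{14}$$

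**Step 4: the exponent.** Put $w_k=\beta_k/n$. Consider the probability vectors $y_k=\gamma_{\bullet k}/\beta_k$ and $y=\alpha(\sigma)/n=\sum_kw_ky_k$. With Euclidean norms, set
$$g_k=1-|y_k|^2+|y_k-y|^2=1-2\langle y_k,y\rangle+|y|^2 .$$
Then $\sum_kw_kg_k=1-|y|^2=2D_\sigma/n^2$. Also $g_k\ge(1-\|y\|_\infty)^2\ge(D_\sigma/n^2)^2$, by (7). Hence
$$\frac{2\mathcal E(\gamma)}{n^2}=\sum_kw_k^2(1-|y_k|^2)\le\sum_kw_k^2g_k=w_1\frac{2D_\sigma}{n^2}-\sum_{k\ge2}w_k(w_1-w_k)g_k .$$
In particular, $\mathcal E(\gamma)\le(1-s/n)D_\sigma\le(1-s/n)D_\lambda$. This is essentially the inequality in [BLST, Theorem 1.10].

If $s\le2n/5$, then $w_1-w_k\ge\frac15$ for $k\ge2$, and we get the stronger bound
$$\mathcal E(\gamma)\le\Bigl(1-\frac sn\Bigr)D_\sigma-\frac{sD_\sigma^2}{10n^3}\le\Bigl(1-\frac sn\Bigr)D_\lambda-\frac{sj^2}{40n}.$$
The last step holds because the middle expression increases with $D_\sigma$ on $[0,n^2/2]$, and $D_\lambda\ge nj/2$.

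Combining (10), (14) and $P_\lambda(o)\ge Q^{D_\lambda}/4$ gives
$$|\phi_\lambda(\mu)|\le4(16n)^{2j}Q^{-sD_\lambda/n},$$
with the stated extra factor when $s\le2n/5$. Finally, $Q^{-sD_\lambda/n}\le4^{j+1}d_\lambda^{-s/(2n)}$ by (7). ∎

## 5. The additive walk

Let $v_i,w_i$ be independent uniform column vectors. Put
$$S_m=\sum_{i=1}^m(v_iw_i^T-w_iv_i^T)\ \text{ in case (S)},\qquad S_m=\sum_{i=1}^mv_iw_i^T\ \text{ in case (L)}.$$

Fix a non-trivial additive character $\Psi$ of $\mathbb F_q$. Let $\langle B,A\rangle=\sum B_{ii'}A_{ii'}$, summed over $i<i'$ in case (S) and over all pairs in case (L). For $B\in\mathcal A$ we have $\langle B,S_1\rangle=v_1^TBw_1$ in both cases. So
$$\mathbb E\,\Psi(\langle B,S_m\rangle)=Q^{-m\operatorname{rk}B}.$$

Let $K_j(A)=\sum_{\operatorname{rk}B=j}\Psi(\langle B,A\rangle)$. These functions are orthogonal for the uniform measure on $\mathcal A$. The squared norm of $K_j$ is the number of $B$ with $\operatorname{rk}B=j$, which is
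$$N_j=u^jQ^{2jn-j^2}\frac{a_na'_n}{a_ja_{n-j}a'_{n-j}},\qquad\tfrac14Q^{j(n-1)}\le N_j\le4Q^{2jn-j^2}.\tag{15}$$
With $k=n-\operatorname{rk}A$, the formulas of Delsarte [De] and Delsarte–Goethals [DG] read
$$K_j(A)=\sum_{i=0}^j(-1)^{j-i}Q^{\binom{j-i}2}\binom{n-i}{j-i}_Q\binom ki_Q(uQ^n)^i.\tag{16}$$
By the $q$-binomial theorem,
$$\sum_jz^jK_j(A)=\sum_i\binom ki_Q(uQ^nz)^i\prod_{l=0}^{n-i-1}(1-Q^lz).$$
Taking $z=Q^{-m}$, Fourier inversion shows that the density of $S_m$ is
$$R_m(A):=|\mathcal A|\,\mathbb P(S_m=A)=\sum_jQ^{-jm}K_j(A)=\frac{a_m}{a_\infty}\,\rho_{m-n}(k).\tag{17}$$

We regard $K_j$, $R_m$ and $k$ as functions on $X$ by taking $A=x-o$. Thus $k(x)=n-\operatorname{rk}(x-o)$.

**Lemma 6.** *On $X$, write $K_j=\sum_\lambda b_j(\lambda)\,d_\lambda\phi_\lambda$.*

1. *We always have $0\le b_j(\lambda)\le4$.*
2. *If $j\le n/20$, then $b_j$ vanishes outside $\mathcal L_0\cup\dots\cup\mathcal L_j$, and $b_j(\lambda)=1+O(Q^{-n/2})$ on $\mathcal L_j$.*

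*Proof.* The kernel $K_j(y-x)$ on $X\times X$ is $G$-invariant and positive semidefinite. The kernels $|X|^{-1}d_\lambda\phi_\lambda(\text{type of }(x,y))$ are the orthogonal projections onto the constituents of $L^2(X)$. So $b_j(\lambda)\ge0$. Since $\sum_jK_j(y-x)=|\mathcal A|\,1_{x=y}$, we also have $\sum_jb_j(\lambda)=|\mathcal A|/|X|\le4$. This proves part 1.

For part 2, note that $\binom{k(x)}i_Q$ counts the submodules of type $o$ and size $i$ in the module attached to the type of $(o,x)$. By (F4), and by (6) on $X_i$ with $t=0$,
$$\binom ki_Q=e_{n-i}(\mathbf 1)\cdot\frac1{|X_i|}\sum_{\nu\text{ of size }i}\frac{d_\nu P_\nu}{P_\nu(o)},$$
where the product is taken in $\mathcal R$. For $i\le j$, Lemma 3 shows that this involves only labels in $\mathcal L_0\cup\dots\cup\mathcal L_i$. By (16), the vanishing claim follows.

For $\lambda\in\mathcal L_j$, only the term $i=j$ of (16) contributes, and
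$$b_j(\lambda)=\frac{(uQ^n)^j}{|X_j|}\cdot\frac{d_{\bar\lambda}}{d_\lambda}\cdot\frac{P_\lambda(o)}{P_{\bar\lambda}(o)}.$$
By (8) and $|X_j|=u^jQ^{j^2}a'_j$, this is $1+O(Q^{-n/2})$. ∎

**Lemma 7.** *The function $\pi$ is a probability distribution. For $x$ uniform in any fibre $Y$ of $\Delta$, the law of $k(x)$ is within $O(Q^{-n/3})$ of $\pi$ in total variation.*

*Proof.* By (15), the law of $k$ under the uniform measure on $\mathcal A$ is
$$\pi_n(k)=N_{n-k}/|\mathcal A|=\pi(k)\bigl(1+O(Q^{k-n})\bigr)\qquad(0\le k\le n).$$
So $\sum_k|\pi_n(k)-\pi(k)|=O(Q^{-n/2})$. Letting $n\to\infty$ shows that $\pi$ has mass one.

Let $\pi_Y$ be the law of $k$ on $Y$. The density of the uniform measure on $Y$ is a sum of unimodular multiples of the $q-1$ spherical functions $\theta\circ\Delta$. Lemma 6(1) therefore gives $|\mathbb E_YK_j|\le4q$. The functions $K_j/\sqrt{N_j}$, for $0\le j\le n$, form an orthonormal basis of $L^2(\pi_n)$. Hence
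$$\|\pi_Y/\pi_n-1\|^2_{L^2(\pi_n)}=\sum_{j\ge1}\frac{|\mathbb E_YK_j|^2}{N_j}=O(Q^{3-n}).$$
The Cauchy–Schwarz inequality finishes the proof. ∎

## 6. Proof of Theorem 2

At high levels we prove slightly more than Theorem 2 asserts. The gain is needed for Theorem 1.

**Proposition 8.** *Let $\delta=1/16000$. If $s\le2n/5$ and $\lambda$ has level $j>n/20$, then*
$$|\phi_\lambda(\mu)|\le d_\lambda^{-(1+\delta)s/(2n)}.$$

*Proof.* Suppose first that $s\ge\sqrt n$. Proposition 5 gives
$$|\phi_\lambda(\mu)|\,d_\lambda^{s/(2n)}\le16(32n)^{2n}Q^{-\delta sn}\le Q^{-\delta sn/2}.$$
This suffices, because $d_\lambda\le|X|\le Q^{n^2}$.

Now suppose that $s<\sqrt n$. Each $A$ with $\operatorname{rk}A=s$ is a possible value of $S_s$, so $\mathbb P(S_s=A)\ge Q^{-2ns}$. By (F3), the probability of a step from $x$ to $y$ is therefore at most $4Q^{2s^2}\,\mathbb P(S_s=y-x)$. Summing over paths,
$$W_t(x)\le(4Q^{2s^2})^t\,\mathbb P(S_{st}=x-o).$$
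Take $t=\lfloor0.99n/s\rfloor$. Apply Parseval's identity on $X$ and on $\mathcal A$, and then (15):
$$d_\lambda|\phi_\lambda(\mu)|^{2t}\le|X|\sum_xW_t(x)^2\le(4Q^{2s^2})^{2t}\sum_iN_iQ^{-2ist}\le Q^{(n-st)^2+O(n^{3/2})}.$$
The last exponent is $10^{-4}n^2+O(n^{3/2})$, while $d_\lambda\ge Q^{n^2/20}/16$ by (7). So the right side is at most $d_\lambda^{0.005}$, and
$$|\phi_\lambda(\mu)|\le d_\lambda^{-0.995/(2t)}\le d_\lambda^{-1.005\,s/(2n)}.\qquad∎$$

*Proof of Theorem 2.* Both parts are trivial at level $0$, so let the level be $j\ge1$.

For large $n$ we have $16(32n)^{2j}\le n^{5j/2}$, and $d_\lambda\ge Q^{5nj/6}$ by (7). Hence $16(32n)^{2j}\le d_\lambda^{3\log_Qn/n}$, and Proposition 5 gives part 1.

For part 2, Proposition 8 covers $j>n/20$. If $j\le n/20$, we may twist so that $\lambda\in\mathcal L_j$. Unless $(Q,j)=(2,1)$, we have $Q^{j^2}a_j=|\mathrm{GL}_j(\mathbb F_Q)|\ge2$. Then (9) gives $d_\lambda\le\frac34Q^{2jn}$, so
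$$d_\lambda^{-s/(2n)}\ge(4/3)^{1/(2n)}Q^{-js}\ge|\phi_\lambda(\mu)|$$
by Proposition 4.

If $(Q,j)=(2,1)$, then $\chi_\lambda$ is the non-trivial constituent of the permutation character of $\mathrm{GL}_n(\mathbb F_2)$ on non-zero vectors. In that case
$$0\le\phi_\lambda(\mu)=\frac{2^{n-s}-2}{2^n-2}\le2^{-s}\le(2^n-2)^{-s/n}.\qquad∎$$

## 7. Proof of Theorem 1

### The profile

Every term of $\rho_c(k)$ is non-negative, and $\rho_c$ is non-decreasing in $k$. For $c\ge0$, this gives $\Phi(c)\le1-\rho_c(0)\le Q^{-c}$. For $c<0$, we have $\rho_c(k)=0$ when $k<|c|$, so $1-\Phi(c)\le\sum_{k\ge|c|}\pi(k)=O(q^{-c^2})$. This proves (2).

Now let $Q\ge3$. If $c\ge0$, then $\rho_c(0)<1$, and with $y=Q^{-c-1}$,
$$\rho_c(1)=\bigl(1+(q-1)y\bigr)\prod_{l\ge1}(1-yQ^{-l})\ge(1+y)(1-y/2)\ge1.$$
So only $k=0$ contributes to $\Phi(c)$. If $c<0$, then
$$\rho_c(|c|)=(uQ^{|c|})^{|c|}a_\infty\ge qa_\infty\ge1,$$
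so only $k<|c|$ contributes. This proves (1).

### The approximation

Put $m=st$ and $c=m-n$, and let $Y$ be the support of $U_t$. We distinguish three ranges.

**Range 1: $m\ge6n/5$.** The two parts of Theorem 2 give $|\phi_\lambda(\mu)|\le d_\lambda^{-0.95s/(2n)}$ for every $s$. The terms of level $0$ in (6) sum to $|X|U_t$. By Cauchy–Schwarz and (7),
$$4\,\mathrm{TV}(t)^2\le\sum_{\text{level}\ge1}d_\lambda|\phi_\lambda(\mu)|^{2t}\le\sum_{j\ge1}q^{4j}(Q^{nj}/16)^{-0.14}=O(Q^{-n/10}).$$
Also $\Phi(c)\le Q^{-n/5}$ by (2). So the theorem holds in this range.

In the other two ranges $m<6n/5$, and $t\ge3$ forces $s<2n/5$.

**Range 2: $c<-\sqrt{n/10}$.** Rank is subadditive, so $W_t$ is supported on $\{k\ge|c|\}$. By Lemma 7, this set has $U_t$-measure $O(q^{-n/10})$. Together with (2), this shows that $\mathrm{TV}(t)$ and $\Phi(c)$ are both $1-O(q^{-n/10})$.

**Range 3: $-\sqrt{n/10}\le c<n/5$.** Unmarked norms are in $L^2(X)$. Let $\Xi$ be the sum of the terms of (6) of level greater than $n/20$. Since $(1+\delta)m/n\ge1+\delta/2$, Proposition 8 gives
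$$\|\Xi\|^2\le q^{2n}(Q^{n^2/20}/16)^{-\delta/2}\le Q^{-n}.\tag{18}$$

For $j\le n/20$, put
$$F_j=\sum_{\lambda\in\mathcal L_j}d_\lambda\overline{\phi_\lambda(\mu)}^{\,t}\phi_\lambda.$$
Summing over the twists $\theta$, the terms of (6) of level $j$ add up to $(q-1)1_YF_j$. Hence
$$|Y|\,W_t=\sum_{j\le n/20}F_j+\frac{\Xi}{q-1}\qquad\text{on }Y.\tag{19}$$

Since $t<6n/5$, Proposition 4 gives $\phi_\lambda(\mu)^t=Q^{-jm}(1+O(nQ^{-n/10}))$ for $\lambda\in\mathcal L_j$. By Lemma 6, orthogonality and (9),
$$\begin{aligned}\|F_j-Q^{-jm}K_j\|^2&\le Q^{-2jm}\Bigl(O(n^2Q^{-n/5})\sum_{\lambda\in\mathcal L_j}d_\lambda+16\sum_{i<j}\sum_{\lambda\in\mathcal L_i}d_\lambda\Bigr)\\&=O\bigl(n^2Q^{-n/5}Q^{-2jc-j^2}\bigr)=O(n^2Q^{-n/10}).\end{aligned}\tag{20}$$
The last step uses $-2jc-j^2\le n/10$.

For the remaining $K_j$, we use $|\mathcal A|\le4|X|$, orthogonality on $\mathcal A$, and (15):
$$\Bigl\|\sum_{j>n/20}Q^{-jm}K_j\Bigr\|^2\le16\sum_{j>n/20}Q^{-2jc-j^2}\le Q^{-n}.\tag{21}$$

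Restricting from $X$ to $Y$ multiplies normalized $L^2$ norms by at most $\sqrt q$. So (17)–(21) give
$$\bigl\|\,|Y|W_t-R_m\bigr\|_{L^2(Y)}=O\bigl(n^2Q^{1/2-n/20}\bigr).\tag{22}$$
Thus the density of the walk is, up to this error, an explicit function of $k$ alone.

Finally, $\mathrm{TV}(t)=\mathbb E_Y(1-|Y|W_t)_+$. By (17), $(1-R_m)_+=(1-\rho_c(k))_++O(Q^{-m})$ uniformly, and $(1-\rho_c(k))_+$ takes values in $[0,1]$. By (22) and Lemma 7,
$$\mathrm{TV}(t)=\sum_k\pi(k)\bigl(1-\rho_c(k)\bigr)_++O\bigl(n^2Q^{1/2-n/20}\bigr).$$
The sum is $\Phi(c)$.

In each of the three ranges, the error is at most $q^{-n/25}$ once $n$ exceeds an absolute constant. ∎
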